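\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\bd}{{\langle xy\rangle}}
\newcommand{\ev}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{The sigma model limit for the quantum Heisenberg antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
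\maketitle

\begin{abstract}
We study the unitary evolution of the spin-$S$ Heisenberg antiferromagnet on a periodic lattice of side $L$ in $d$ dimensions, started from a slowly varying N\'eel texture at temperature $T\geq0$. We prove that on times of order $L$ the staggered magnetisation follows the classical $O(3)$ non-linear sigma model, i.e.\ the wave map equation, as long as its solution is smooth. For $d\geq3$ and textures of zero total topological charge the mean square error is $O(1/S+T+L^{-2})$. No relation between $S$, $T$ and $L$ is required, so the hydrodynamic limit may be taken first, and no ergodic hypothesis is made. For $d=2$ one needs $T\log L\to0$, and for the chain at zero temperature $(\log L)/S\to0$. We show that these conditions are necessary. The proof carries the combination of a counting functional and an energy estimate, used by von Keler and Teufel for confined bosons, over to a system whose ground state is not known. The energy estimate comes from reflection positivity.
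\end{abstract}

\section{Introduction}

The subject of this paper is a system of quantum spins of size $S$ on the lattice $\Lambda=(\Z/L\Z)^d$, with antiferromagnetic exchange between nearest neighbours. With $\eps:=1/L$, its Hamiltonian reads
\begin{equation}\label{ham}
H(t)=H_0+\frac{\eps^2}{2}\sum_{x} s_x\cdot Ks_x-\eps\sum_{x} h(t,\eps x)\cdot s_x\,,
\qquad H_0=\frac12\sum_{\bd}|s_x+s_y|^2\,.
\end{equation}
Here $s_x$ is the spin operator at $x$ divided by $S$, the matrix $K$ describes an anisotropy, and $h$ is an external magnetic field. Since $|s_x|^2=1+1/S$, the operator $H_0$ equals $\sum_\bd s_x\cdot s_y$ up to a constant. The powers of $\eps$ are such that each term contributes an energy of order $\eps^2$ per site to a N\'eel pattern whose direction varies on the scale $L$. Temperatures are measured in the units of \eqref{ham}, in which the N\'eel temperature for $d\geq 3$ is of order one.

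In informal terms, our result is the following. Let $\eta_x:=(-1)^{x_1+\dots+x_d}$, and suppose that initially the system is in equilibrium around a texture $s_x\approx\eta_x m(0,\eps x)+\eps\ell(0,\eps x)$. Then the state keeps this form on the time scale on which a spin wave crosses the system. For $h=0$ and $K=0$ the N\'eel vector $m$ solves the wave map equation
\begin{equation}\label{wm}
m\times\big(\partial_t^2m-4d\,\Delta m\big)=0\,,\qquad |m|=1\,,
\end{equation}
and the magnetisation is $\ell=\frac1{4d}\,m\times\partial_tm$. For $d\geq3$ the mean square error is of order $1/S+T+\eps^2$. In lower dimensions we determine how large $L$ may be.

Equation \eqref{wm} is the field equation of the $O(3)$ non-linear sigma model. Its linearisation is part of the hydrodynamic theory of Halperin and Hohenberg \cite{HH}, and the non-linear equation appears in \cite{AM,Mi}. Haldane \cite{H1,H2} obtained the sigma model from the quantum chain by a formal expansion for large spin and long wavelength, and Chakravarty, Halperin and Nelson \cite{CHN} based the theory of planar antiferromagnets on it. In these applications the wavelength is far larger than $S$ and $1/T$. To our knowledge, \eqref{wm} has not been derived from the Schr\"odinger equation in this regime.

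Much is known rigorously about equilibrium. Lieb \cite{L73} established the classical limit of the free energy. N\'eel order was proved by Dyson, Lieb and Simon \cite{DLS}, who extended the infrared bounds of Fr\"ohlich, Simon and Spencer \cite{FSS} to quantum spins; see \cite{NP,KLS} for ground states. The closest dynamical result that we know of is due to Fr\"ohlich, Knowles and Lenzmann \cite{FKL}. They prove convergence to classical lattice spins as $S\to\infty$, uniformly in the volume, on bounded intervals of microscopic time. During such an interval a spin wave travels a bounded number of lattice spacings. This route therefore leads to \eqref{wm} only if $S\to\infty$ is taken before $L\to\infty$. Continuum equations have also been derived for mean-field couplings of macroscopic range \cite{MPS,FKL}. For short-range Hamiltonian systems at positive temperature the standard tool is Yau's relative entropy method \cite{Y}, which has been used together with added noise \cite{OVY} or an ergodic hypothesis \cite{NY}.

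We start from the work of von Keler and Teufel \cite{KT} on bosons in a thin waveguide, later extended in \cite{BT}. There a mean-field limit is taken together with a singular second limit. Following Pickl \cite{P11,P15}, they apply Gr\"onwall's lemma to the sum of a functional that counts particles outside the condensate and an energy, from which the divergent energy of the transverse ground state has been subtracted. The terms that counting alone cannot control are bounded by an energy estimate. The antiferromagnet has the same structure, since a spin $S$ consists of $2S$ bosons and $\eps\to0$ confines the spins to N\'eel configurations. The new difficulty is that the energy to be subtracted belongs to a gapless, correlated state that is not known explicitly. Its size per site is of order $1/S+T$, while we need an accuracy $o(\eps^2)$. We never compute it. Instead we observe that the dangerous terms are exactly those produced by rotating one end of each bond, and that by reflection positivity such rotations cannot lower the free energy.

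\section{Main result}

The Hilbert space is $\bigotimes_{x\in\Lambda}\mathbb{C}^{2S+1}$. The components of $s_x$ have norm one and satisfy
\begin{equation}\label{ccr}
\big[s^{(a)}_x,s^{(b)}_y\big]=\frac{\im}{S}\,\delta_{xy}\sum_c\epsilon_{abc}\,s_x^{(c)}\,.
\end{equation}
For a triple $v$ of self-adjoint operators we set $|v|^2:=\sum_a(v^{(a)})^2$. Sums over $\bd$ contain each nearest neighbour bond once, with $\eta_x=1$. We write $y\sim x$ for neighbours, $\mathsf e_1,\dots,\mathsf e_d$ for the lattice unit vectors, and $\ev{A}_\Gamma:=\Tr\Gamma A$ for a density matrix $\Gamma$. The state evolves according to
\begin{equation}\label{schr}
\frac{\im\eps}{S}\,\frac{\D}{\D t}\Gamma(t)=[H(t),\Gamma(t)]\,.
\end{equation}
In the presence of $h$ and $K$, equation \eqref{wm} is replaced by the following system on $\TT^d=(\R/\Z)^d$:
\begin{equation}\label{eff}
\partial_tm=(4d\,\ell-h)\times m\,,\qquad
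\partial_t\ell=m\times(\Delta m-Km)-h\times\ell\,,\qquad |m|=1\,,\quad m\cdot\ell=0\,.
\end{equation}
Existence of solutions is recalled in Appendix~\ref{app}. We work under the following hypotheses.

\begin{itemize}
\item[\bf A1] {\em Parameters}: $d\geq1$, $L\geq4$ is even, $S\in\{\frac12,1,\frac32,\dots\}$, and $T\geq0$.
\item[\bf A2] {\em Fields and effective solution}: $K$ is a real symmetric $3\times3$ matrix, the functions $h,m,\ell:[0,t_*]\times\TT^d\to\R^3$ are smooth, and \eqref{eff} holds.
\item[\bf A3] {\em Topology}: There is a smooth unit vector field $e:\TT^d\to\R^3$ orthogonal to $m(0,\cdot)$.
\end{itemize}

\begin{rem}
Assumption {\bf A3} enters only Theorem~\ref{thm2}. It is automatic for $d=1$. For $d\geq2$ it says that $m(0,\cdot)$ has degree zero on each two-dimensional coordinate torus. Skyrmions are thus allowed if their total charge vanishes. The solution need not be small.
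\end{rem}

Throughout, $A\lesssim B$ means $A\leq CB$ with a constant that depends only on $d,K,t_*,h,m,\ell$ and $e$. In particular, $C$ is independent of $S$, $L$, $T$ and the state. The same applies to $O(\cdot)$.

We compare the spins with the unit vectors
\begin{equation}\label{sigma}
\sigma_x(t):=\frac{\eta_x\,m(t,\eps x)+\eps\,\ell(t,\eps x)}{\sqrt{1+\eps^2|\ell(t,\eps x)|^2}}\,.
\end{equation}
Let $F:=-T\log\Tr\E^{-H_0/T}$ be the exact free energy of $H_0$. For $T=0$ it is the ground state energy.

\begin{defn}
For a density matrix $\Gamma$ and unit vectors $\sigma=(\sigma_x)_{x\in\Lambda}$ put $u_x:=s_x-\sigma_x$ and
\begin{align*}
\alpha(\Gamma,\sigma)&:=\frac1{L^d}\sum_x\ev{|u_x|^2}_\Gamma\,,\\
\cE(\Gamma,\sigma)&:=\frac1{\eps^2L^d}\Big(\frac12\sum_\bd\ev{|u_x+u_y|^2}_\Gamma+T\Tr\Gamma\log\Gamma-F\Big)\,.
\end{align*}
We abbreviate $\alpha(t):=\alpha(\Gamma(t),\sigma(t))$ and $\cE(t):=\cE(\Gamma(t),\sigma(t))$.
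\end{defn}

We will see that $\cE\geq0$. The deviation of $\Gamma(t)$ from the solution of \eqref{eff} is measured by
\begin{align*}
\cD(t):={}&\frac1{L^d}\sum_x\ev{|\eta_xs_x-m(t,\eps x)|^2}_{\Gamma(t)}\\
&+\frac1{L^d}\sum_x\sum_{j=1}^d\Big|\tfrac1\eps\ev{s_x+s_{x+\mathsf e_j}}_{\Gamma(t)}-2\ell(t,\eps x)+\eta_x\partial_jm(t,\eps x)\Big|^2 .
\end{align*}
The first line controls the mean and the fluctuations of the N\'eel vector. The second line resolves the magnetisation and the gradient of the N\'eel vector, both of which are of order $\eps$ on the lattice.

\begin{thm}\label{thm1}
Assume {\bf A1} and {\bf A2}. Then every solution of \eqref{schr} satisfies, for all $t\in[0,t_*]$,
\[
\cD(t)+\alpha(t)+\cE(t)\;\lesssim\;\alpha(0)+\cE(0)+\eps^2\,.
\]
\end{thm}

It remains to see how small the right side can be. A natural initial state is obtained by letting the magnet equilibrate in a weak field that imprints the texture. Let $\Gamma_{\rm in}$ be the Gibbs state at temperature $T$, or any ground state if $T=0$, of
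\[
H_{\rm in}:=H_0-\sum_x\Big(2\eps^2\sigma_x(0)+\sum_{y\sim x}\big(\sigma_x(0)+\sigma_y(0)\big)\Big)\cdot s_x\,.
\]
The field has a slowly varying part of order $\eps$ and a staggered part of order $\eps^2$. Set
\[
\delta_0:=\begin{cases}
(\log L)/S & d=1\,,\\
1/S+T\log L & d=2\,,\\
1/S+T & d\geq3\,,
\end{cases}
\qquad\qquad
\delta:=\begin{cases}
\delta_0+\eps^2+TL\log L & d=1\,,\\
\delta_0+\eps^2 & d\geq2\,.
\end{cases}
\]

\begin{thm}\label{thm2}
Assume {\bf A1}--{\bf A3}.
\begin{enumerate}[(a)]
\item We have $\alpha(\Gamma_{\rm in},\sigma(0))+\cE(\Gamma_{\rm in},\sigma(0))\lesssim\delta$. Hence the solution of \eqref{schr} with $\Gamma(0)=\Gamma_{\rm in}$ obeys
\[
\sup_{0\leq t\leq t_*}\cD(t)\lesssim\delta\,.
\]
Without {\bf A3} both bounds hold with $\delta\log L$ in place of $\delta$.
\item Every density matrix $\Gamma$ satisfies
$\ \alpha(\Gamma,\sigma(0))+\eps\,\cE(\Gamma,\sigma(0))\gtrsim\min\{1,\delta_0\}$.
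\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item For $d\geq3$, and for $d=2$ and $T=0$, one may let $L\to\infty$ at fixed $S$ and $T$, and the error remains $O(1/S+T)$. In this limit the energy of the quantum and thermal fluctuations exceeds that of the texture by an unbounded factor.

\item Let $d\geq2$ or $T=0$, and consider a sequence of parameters with $L\to\infty$. If $\delta_0\to0$, the sigma model describes the dynamics by Theorem~\ref{thm2}(a). Otherwise Theorem~\ref{thm2}(b) and $\alpha(0)\lesssim\cD(0)+\eps^2$ show that $\cD(0)\to0$ fails for every sequence of states with bounded $\cE$. The condition $\delta_0\to0$ is therefore sharp. For $d=1$ and $T>0$ our two bounds do not match.

\item In low dimensions the error stays small up to $L=\E^{cS}$ ($d=1$, $T=0$) and $L=\E^{c/T}$ ($d=2$), with $c$ small. Up to the value of $c$, these are the correlation lengths predicted in \cite{H1} and \cite{CHN}. Our theorems say nothing about the Haldane gap or the topological term in the action, which does not affect \eqref{wm}.

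\item At fixed $S$ and $T$ one expects an exact limit equation with renormalised stiffness and susceptibility \cite{HH}. We do not prove this. We also make no claim about local equilibrium at later times, which is why ergodicity is not needed.
\end{enumerate}
\end{rem}

\section{Outline of the proof and the main argument}

The quantity $\alpha$ is a counting functional in the sense of \cite{P11}. To see this, realise $\mathbb C^{2S+1}$ as the space of $2S$ bosons with one-particle space $\mathbb C^2$. Let $q_i$ project the $i$th boson onto the spinor that points in the direction $-\sigma_x$. Then
\begin{equation}\label{count}
|u_x|^2=\frac1S+2(1-\sigma_x\cdot s_x)=\frac1S+\frac{2}{S}\sum_{i=1}^{2S}q_i\,.
\end{equation}
So $\alpha-1/S$ is four times the mean fraction of bosons outside the local condensates. Counting site by site has been used for the Bose--Hubbard model in \cite{FPP}. By itself it gives here only $|\dot\alpha|\lesssim\alpha/\eps+\eps^2$, which is useless once $L\gg\log S$. As in \cite{KT}, we therefore add the energy.

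For a family $v=(v_x)$ of vectors or of triples of operators let
\[
(Jv)_x:=\sum_{y\sim x}(v_x+v_y)+\eps^2Kv_x\,.
\]
Then $J$ is a real symmetric matrix, and $H=\frac12\sum_xs_x\cdot(Js)_x-\eps\sum_xh_x\cdot s_x$ with $h_x:=h(t,\eps x)$. The mean field of the configuration \eqref{sigma} and its defect in the classical lattice equation are
\[
b_x:=(J\sigma)_x-\eps h_x\,,\qquad r_x:=\eps\,\partial_t\sigma_x-b_x\times\sigma_x\,.
\]

\begin{lem}\label{lem:cons}
For all $t\in[0,t_*]$, $x\in\Lambda$ and $y\sim x$ we have
$\ |b_x|\lesssim\eps$, $\ |b_x-b_y|\lesssim\eps^2$ and $\ |r_x|\lesssim\eps^3$.
\end{lem}

For triples of operators we use the symmetrised cross product
\[
(v\wedge w)^{(a)}:=\frac12\sum_{b,c}\epsilon_{abc}\big(v^{(b)}w^{(c)}+w^{(c)}v^{(b)}\big)\,.
\]
It is bilinear, it satisfies $v\wedge v=0$, and it equals $v\times w$ if the components of $v$ commute with those of $w$.

\begin{prop}\label{prop:der}
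Let $\ev\cdot=\ev\cdot_{\Gamma(t)}$ and $\cK(t):=\frac1{2L^d}\sum_x\ev{u_x\cdot Ku_x}$. Then
\begin{align}
\frac\eps2\,\frac{\D}{\D t}\alpha&=-\mathrm I(\sigma)-\mathrm{II}(\sigma)-\frac1{L^d}\sum_xr_x\cdot\ev{u_x}\,,\label{der1}\\
\eps^3\frac{\D}{\D t}(\cE+\cK)&=-\mathrm I(b)-\mathrm{II}(b)-\frac1{L^d}\sum_xr_x\cdot\ev{(Ju)_x}\,,\label{der2}
\end{align}
where, for $\varphi:\Lambda\to\R^3$,
\[
\mathrm I(\varphi):=\frac1{L^d}\sum_\bd(\varphi_x-\varphi_y)\cdot\ev{u_y\times u_x}\,,\qquad
\mathrm{II}(\varphi):=\frac{\eps^2}{L^d}\sum_x\varphi_x\cdot\ev{Ku_x\wedge u_x}\,.
\]
\end{prop}

The difficult term is I, the spin current carried by the fluctuations. It has to be of order $\eps$. The Cauchy--Schwarz inequality would bring in $\ev{|u_x+u_y|^2}$, which contains the whole fluctuation energy and does not tend to zero with $\eps$. The following energy estimate involves only the excess over $F$.

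\begin{prop}\label{prop:en}
For every density matrix $\Gamma$, all unit vectors $\sigma_x$ and all $a_{xy}\in\R^3$,
\begin{align}
\frac1{L^d}\sum_\bd\big|\ev{u_x+u_y}_\Gamma\big|^2&\leq2\eps^2\,\cE(\Gamma,\sigma)\,,\label{en1}\\
\Big|\frac1{L^d}\sum_\bd a_{xy}\cdot\ev{u_y\times u_x}_\Gamma\Big|&\leq\eps\,\max_\bd|a_{xy}|\,\Big(\cE(\Gamma,\sigma)+\frac d2\,\alpha(\Gamma,\sigma)\Big)\,.\label{en2}
\end{align}
In particular $\cE(\Gamma,\sigma)\geq0$.
\end{prop}

Theorem~\ref{thm2} will be reduced to the constant texture $\sigma^0_x:=\eta_x\mathbf z$, where $\mathbf z=(0,0,1)$. Put
\[
N_x:=\eta_xs_x\,,\qquad w_x:=s_x-\sigma_x^0\,,\qquad H_\kappa:=H_0+\kappa\sum_x\big(1-N_x^{(3)}\big)\,.
\]
For $T>0$ let $\Gamma_\kappa$ be the Gibbs state of $H_\kappa$ and $\ev\cdot_\kappa$ its expectation.

\begin{prop}\label{prop:pin}
Let $T>0$.
\begin{enumerate}[(a)]
\item For every $\kappa\geq 0$, $\ev{|w_x|^2}_\kappa$ is independent of $x$, and $\ev{w_x\times w_y}_\kappa=0$ for $y\sim x$.
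\item For $\kappa=\eps^2$ we have $\alpha(\Gamma_\kappa,\sigma^0)+\cE(\Gamma_\kappa,\sigma^0)\lesssim\delta$.
\item Every density matrix $\Gamma$ satisfies $\alpha(\Gamma,\sigma^0)+2\eps\,\cE(\Gamma,\sigma^0)\gtrsim\min\{1,\delta_0\}$.
\end{enumerate}
\end{prop}

These four statements are proved in Section~\ref{sec:proofs}. We now deduce the theorems from them.

\begin{proof}[Proof of Theorem~\ref{thm1}]
By \eqref{en2} and Lemma~\ref{lem:cons},
\[
|\mathrm I(\sigma)|\lesssim\eps(\cE+\alpha)\,,\qquad|\mathrm I(b)|\lesssim\eps^3(\cE+\alpha)\,.
\]
The Cauchy--Schwarz inequality gives $|\mathrm{II}(\sigma)|\lesssim\eps^2\alpha$ and $|\mathrm{II}(b)|\lesssim\eps^3\alpha$. The last term in \eqref{der1} is $O(\eps^3\sqrt\alpha)$. By \eqref{en1}, the last term in \eqref{der2} is $O(\eps^4\sqrt\cE+\eps^5\sqrt\alpha)$. Hence
\[
\Big|\frac{\D}{\D t}\alpha\Big|+\Big|\frac{\D}{\D t}(\cE+\cK)\Big|\lesssim\cE+\alpha+\eps^2\,.
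\]
Since $|\cK|\leq\frac12\|K\|\alpha$, the function $\beta:=\cE+\cK+(1+\|K\|)\alpha$ satisfies $\cE+\alpha\leq\beta\lesssim\cE+\alpha$. Thus $\dot\beta\lesssim\beta+\eps^2$, and Gr\"onwall's lemma bounds $\alpha(t)+\cE(t)$ as claimed.

Finally, \eqref{sigma} implies
\[
\eta_x\sigma_x=m+O(\eps)\,,\qquad\sigma_x+\sigma_{x+\mathsf e_j}=2\eps\ell-\eps\eta_x\partial_jm+O(\eps^2)\,,
\]
with $m$, $\ell$ and $\partial_jm$ evaluated at $(t,\eps x)$. Together with \eqref{en1} this gives $\cD\leq2\alpha+4\cE+O(\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Write $\sigma=\sigma(0)$. Expanding the squares shows that
\[
\eps^2L^d\big(\alpha(\Gamma,\sigma)+\cE(\Gamma,\sigma)\big)=\ev{H_{\rm in}}_\Gamma+T\Tr\Gamma\log\Gamma+\text{const}\,.
\]
So $\Gamma_{\rm in}$ minimises $\alpha+\cE$, and for (a) it suffices to find one good trial state. At fixed $L$ and $S$, the quantity $\cE(\Gamma,\sigma)$ is continuous in $T\geq0$, uniformly in $\Gamma$. We may therefore assume $T>0$ in both parts.

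{\em Local rotations.} Let $n_x:=\eta_x\sigma_x=m(0,\eps x)+O(\eps)$. We choose $R_x\in SO(3)$ with $R_x\mathbf z=n_x$. Under {\bf A3}, take the matrix with columns $e$, $m\times e$, $m$ at the point $\eps x$, and compose it with the shortest rotation from $m(0,\eps x)$ to $n_x$. Then
\begin{equation}\label{frame}
\|R_x-R_y\|\lesssim\eps\qquad\text{for }y\sim x\,.
\end{equation}
Without {\bf A3}, pick a unit vector $v$ that is parallel to no $n_x$, set $e_x:=v\times n_x/|v\times n_x|$, and take the columns $e_x$, $n_x\times e_x$, $n_x$. Then $\|R_x-R_y\|^2\lesssim\min\{1,\eps^2|v\times n_x|^{-2}\}$. The average of this bound over the sphere of all $v$ is $O(\eps^2\log L)$. For a suitable $v$ we thus have
\begin{equation}\label{frame2}
\frac1{L^d}\sum_\bd\|R_x-R_y\|^2\lesssim\eps^2\log L\,.
\end{equation}

Let $U$ be a product of one-site unitaries with $U^*s_xU=R_xs_x$, so that $U^*u_xU=R_xw_x$. If $\Gamma=U\Gamma'U^*$, the two states have the same entropy, $\alpha(\Gamma,\sigma)=\alpha(\Gamma',\sigma^0)$, and
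\begin{equation}\label{rot}
\begin{aligned}
\eps^2L^d\big(\cE(\Gamma,\sigma)-\cE(\Gamma',\sigma^0)\big)
&=\sum_\bd\ev{w_x\cdot(R_x^{\mathsf T}R_y-1)w_y}_{\Gamma'}\\
&=-\sum_\bd\ev{u_x\cdot(R_xR_y^{\mathsf T}-1)u_y}_\Gamma\,.
\end{aligned}
\end{equation}
For any rotation $R$, the symmetric part of $R-1$ is $-\frac12(R-1)^{\mathsf T}(R-1)$. The antisymmetric part has the form $a\times{}$ with $|a|\leq\|R-1\|$.

{\em Part (a).} Take $\Gamma'=\Gamma_\kappa$ with $\kappa=\eps^2$. By Proposition~\ref{prop:pin}(a) the antisymmetric parts do not contribute to the first line of \eqref{rot}. Applying Cauchy--Schwarz to the symmetric parts, we get
\[
\cE(\Gamma,\sigma)\leq\cE(\Gamma_\kappa,\sigma^0)+\alpha(\Gamma_\kappa,\sigma^0)\,\frac1{2\eps^2L^d}\sum_\bd\|R_x-R_y\|^2\,.
\]
Proposition~\ref{prop:pin}(b) and \eqref{frame} or \eqref{frame2} give the bound at time zero. The bound on $\cD$ follows from Theorem~\ref{thm1}.

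{\em Part (b).} Given $\Gamma$, let $\Gamma'=U^*\Gamma U$. In the second line of \eqref{rot} we estimate the antisymmetric parts by \eqref{en2} and the symmetric parts by Cauchy--Schwarz. With \eqref{frame} this gives $\cE(\Gamma',\sigma^0)\lesssim\cE(\Gamma,\sigma)+\alpha(\Gamma,\sigma)$. Now apply Proposition~\ref{prop:pin}(c) to $\Gamma'$.
\end{proof}

\section{Proofs of the Propositions}\label{sec:proofs}

\subsection{Preliminaries}

Let $v,w$ be triples of self-adjoint operators. For an orthogonal matrix $R$ we have $|Rv|^2=|v|^2$, whether or not the components of $v$ commute. For any real $3\times3$ matrix $X$,
\begin{equation}\label{cs}
\big|\ev{v\cdot Xw}_\Gamma\big|\leq\tfrac12\|X\|\,\ev{|v|^2+|w|^2}_\Gamma\,.
\end{equation}
This is the Cauchy--Schwarz inequality for the triples $v\Gamma^{1/2}$ and $Xw\Gamma^{1/2}$ of Hilbert--Schmidt operators. We also use the Gibbs variational principle: for self-adjoint $A$ and $T>0$,
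\begin{equation}\label{gibbs}
\ev A_\Gamma+T\Tr\Gamma\log\Gamma\geq-T\log\Tr\E^{-A/T}\,,
\end{equation}
with equality for the Gibbs state of $A$.

For $R_{xy}=1$ the next lemma is Gaussian domination \cite{FSS,DLS,FILS}. For $p_{xy}=0$ it is a diamagnetic inequality; reflection positivity was applied to gauge fields in this way in \cite{BFS,L94}. We need both deformations at once, so we give the proof, which follows the method of these papers.

\begin{lem}\label{lem:gd}
Let $T>0$ and $\kappa\geq0$. For $R_{xy}\in SO(3)$ and $p_{xy}\in\R^3$ set
\[
H_\kappa[R,p]:=\frac12\sum_\bd|s_x+R_{xy}s_y+p_{xy}|^2+\kappa\sum_x\big(1-N_x^{(3)}\big)\,.
\]
Then $\Tr\E^{-H_\kappa[R,p]/T}\leq\Tr\E^{-H_\kappa/T}$.
\end{lem}

\begin{proof}
For Hermitian matrices $A,B,C_j,D_j$ of equal size define
\[
Z(A,C;B,D):=\Tr\exp\Big(-\frac1T\Big[A\otimes1+1\otimes\overline B+\frac12\sum_j\big(C_j\otimes1-1\otimes\overline{D_j}\big)^2\Big]\Big)\,,
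\]
where the bar denotes entrywise complex conjugation. Let $\tau=1/(nT)$. For a standard Gaussian variable $\xi$,
\[
\E^{-\frac\tau2(C_j\otimes1-1\otimes\overline{D_j})^2}=\mathbb E\Big[\E^{\im\sqrt\tau\xi C_j}\otimes\overline{\E^{\im\sqrt\tau\xi D_j}}\Big]\,.
\]
With independent copies $\xi_{kj}$ of $\xi$, Trotter's formula therefore gives
\[
Z(A,C;B,D)=\lim_{n\to\infty}\mathbb E\big[\theta_n(A,C)\,\overline{\theta_n(B,D)}\big]\,,\qquad
\theta_n(A,C):=\Tr\prod_{k=1}^n\Big(\E^{-\tau A}\prod_j\E^{\im\sqrt\tau\xi_{kj}C_j}\Big)\,.
\]
By Cauchy--Schwarz,
\begin{equation}\label{rp}
Z(A,C;B,D)^2\leq Z(A,C;A,C)\,Z(B,D;B,D)\,.
\end{equation}

The bond terms allowed in $H_\kappa[R,p]$ are exactly the operators $\frac12|GN_x-G'N_y|^2$, where $G,G'$ are orientation preserving affine isometries of $\R^3$. This description is symmetric in $x$ and $y$. Call a bond {\em trivial} if its term equals $\frac12|N_x-N_y|^2$. This is the case whenever $G=G'$.

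The partition function is continuous in $(R,p)$ and tends to zero as $\max|p_{xy}|\to\infty$, so it has maximisers. Choose one with the least number $\nu$ of non-trivial bonds, and suppose that $\nu>0$. Cut $\Lambda$ into two halves $\Lambda_\pm$ along a pair of opposite hyperplanes, one of which bisects a non-trivial bond. Let $x\mapsto\bar x$ be the corresponding reflection. Each cut bond joins some $x\in\Lambda_+$ to $\bar x$, and $\eta_{\bar x}=-\eta_x$ for all $x$.

The matrices $-\overline{s^{(a)}}$ satisfy \eqref{ccr} and act irreducibly, so they are unitarily equivalent to the $s^{(a)}$. We can thus identify the Hilbert spaces of the two halves so that, for $x\in\Lambda_+$, the operators $N_x$ and $N_{\bar x}$ become $N_x\otimes1$ and $1\otimes\overline{N_x}$. The partition function then has the form $Z(A,C;B,D)$. Here $A$ and $\overline B$ collect the terms inside $\Lambda_+$ and $\Lambda_-$, which are polynomials in the spins with real coefficients. The $C_j$ and $D_j$ are the components of $GN_x$ and $G'N_x$ on the cut bonds.

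The two factors on the right of \eqref{rp} are again partition functions of operators $H_\kappa[R,p]$. In each of them one half has been replaced by the mirror image of the other, and all cut bonds are trivial. By \eqref{rp} both are maximisers. If $\nu_\pm$ denotes the number of non-trivial bonds inside $\Lambda_\pm$, they have $2\nu_+$ and $2\nu_-$ non-trivial bonds. Since $\nu_++\nu_-<\nu$, one of these numbers is smaller than $\nu$, a contradiction. Hence $\nu=0$.
\end{proof}

Let $T>0$, and let $E_i$ and $\pi_i$ be the eigenvalues of $H_\kappa$ and $\Gamma_\kappa$ in a common eigenbasis. For self-adjoint $A$ define
\[
\chi(A):=\sum_{i,j}|A_{ij}|^2\,\frac{\pi_i-\pi_j}{E_j-E_i}\,,\qquad
c(A):=\ev{[A,[H_\kappa,A]]}_\kappa=\sum_{i,j}|A_{ij}|^2(\pi_i-\pi_j)(E_j-E_i)\,.
\]
The quotient is to be read as $\pi_i/T$ if $E_i=E_j$. By Duhamel's formula, the first two derivatives of $\lambda\mapsto T\log\Tr\E^{-(H_\kappa-\lambda A)/T}$ at zero are $\ev A_\kappa$ and $\chi(A-\ev A_\kappa)$. The following inequalities are standard, see \cite{DLS}; the last one is Bogoliubov's.

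\begin{lem}\label{lem:corr}
For self-adjoint $A$ and $Y$,
\[
T\chi(A)\leq\ev{A^2}_\kappa\leq T\chi(A)+\tfrac12\sqrt{\chi(A)\,c(A)}\,,\qquad\big|\ev{[A,Y]}_\kappa\big|^2\leq\chi(A)\,c(Y)\,.
\]
\end{lem}

\begin{proof}
We have $\ev{A^2}_\kappa=\sum|A_{ij}|^2\frac12(\pi_i+\pi_j)$. The number $T(\pi_i-\pi_j)/(E_j-E_i)$ is the logarithmic mean of $\pi_i$ and $\pi_j$. It therefore lies between $\frac12(\pi_i+\pi_j)-\frac12|\pi_i-\pi_j|$ and $\frac12(\pi_i+\pi_j)$. It remains to apply Cauchy--Schwarz to $\sum|A_{ij}|^2|\pi_i-\pi_j|$ and to $\ev{[A,Y]}_\kappa=\sum(\pi_i-\pi_j)A_{ij}Y_{ji}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cons} and Proposition~\ref{prop:der}}

\begin{proof}[Proof of Lemma~\ref{lem:cons}]
By \eqref{sigma}, $\sigma_x=\eta_x\tilde m(t,\eps x)+\eps\tilde\ell(t,\eps x)$, where $\tilde m-m$, $\tilde\ell-\ell$ and their derivatives are $O(\eps^2)$. Since $\eta_y=-\eta_x$ for $y\sim x$, Taylor expansion yields
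\[
b_x=\eps\,(4d\,\ell-h)-\eps^2\eta_x(\Delta m-Km)+O(\eps^3)\,,
\]
with all functions evaluated at $(t,\eps x)$. The term of order $\eps$ is not staggered, and the first two bounds follow. Moreover,
\begin{align*}
b_x\times\sigma_x&=\eps\,\eta_x(4d\,\ell-h)\times m+\eps^2\big(m\times(\Delta m-Km)-h\times\ell\big)+O(\eps^3)\,,\\
\eps\,\partial_t\sigma_x&=\eps\,\eta_x\partial_tm+\eps^2\partial_t\ell+O(\eps^3)\,.
\end{align*}
By \eqref{eff} the difference is $O(\eps^3)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:der}]
For a time-dependent observable $A$, equation \eqref{schr} gives
\[
\eps\frac{\D}{\D t}\ev A=\ev{\im S[H,A]+\eps\,\partial_tA}\,.
\]
From \eqref{ccr}, the Leibniz rule and the symmetry of $J$ we obtain
\begin{equation}\label{heis}
\im S[H,s_x]=\big((Js)_x-\eps h_x\big)\wedge s_x=b_x\times\sigma_x+b_x\times u_x+(Ju)_x\times\sigma_x+(Ju)_x\wedge u_x\,.
\end{equation}

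First let $A=\frac12|u_x|^2$. By \eqref{count} it equals $-\sigma_x\cdot s_x$ plus a number, so
\begin{align*}
\im S[H,A]&=-\sigma_x\cdot(b_x\times u_x)-\sigma_x\cdot\big((Ju)_x\wedge u_x\big)\,,\\
\eps\,\partial_tA&=-(b_x\times\sigma_x)\cdot u_x-r_x\cdot u_x\,.
\end{align*}
The first terms of the two lines cancel.

Next let $A=\frac12\sum_xu_x\cdot(Ju)_x$. It equals $H-\sum_xb_x\cdot s_x$ plus a number, so
\begin{align*}
\im S[H,A]&=-\sum_xb_x\cdot\big((Ju)_x\times\sigma_x\big)-\sum_xb_x\cdot\big((Ju)_x\wedge u_x\big)\,,\\
\eps\,\partial_tA&=-\sum_x(b_x\times\sigma_x)\cdot(Ju)_x-\sum_xr_x\cdot(Ju)_x\,.
\end{align*}
Again the first terms cancel. The evolution is unitary, so $\Tr\Gamma(t)\log\Gamma(t)$ is constant. Consequently $\ev A-\eps^2L^d(\cE+\cK)$ does not depend on $t$.

Finally, $u_x\wedge u_x=0$, and operators at different sites commute. Therefore
\[
(Ju)_x\wedge u_x=\sum_{y\sim x}u_y\times u_x+\eps^2Ku_x\wedge u_x\,.
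\]
Collecting the two contributions of each bond gives
$L^{-d}\sum_x\varphi_x\cdot\ev{(Ju)_x\wedge u_x}=\mathrm I(\varphi)+\mathrm{II}(\varphi)$. This proves \eqref{der1} and \eqref{der2}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:en}}

The triple $u_x+R_{xy}u_y+p_{xy}$ differs from $s_x+R_{xy}s_y$ by a constant vector. Lemma~\ref{lem:gd} with $\kappa=0$ and \eqref{gibbs} therefore imply
\[
\frac12\sum_\bd\ev{|u_x+R_{xy}u_y+p_{xy}|^2}_\Gamma+T\Tr\Gamma\log\Gamma\geq F
\]
for $T>0$, and by continuity for $T=0$. By the definition of $\cE$ this means that
\begin{equation}\label{master}
\frac1{2L^d}\sum_\bd\ev{|u_x+u_y|^2-|u_x+R_{xy}u_y+p_{xy}|^2}_\Gamma\leq\eps^2\cE(\Gamma,\sigma)\,.
\end{equation}
The choice $R_{xy}=1$, $p_{xy}=-\ev{u_x+u_y}_\Gamma$ gives \eqref{en1}.

For \eqref{en2} we may assume by homogeneity that $\max|a_{xy}|=\eps$. Let $X_{xy}$ be the antisymmetric matrix $v\mapsto a_{xy}\times v$, and choose $p_{xy}=0$ and $R_{xy}=\E^{\mp X_{xy}}$. Then $\|R_{xy}-1\pm X_{xy}\|\leq\eps^2/2$. Since $|R_{xy}u_y|^2=|u_y|^2$, the left side of \eqref{master} equals
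\[
-\frac1{L^d}\sum_\bd\ev{u_x\cdot(R_{xy}-1)u_y}_\Gamma\,.
\]
We have $u_x\cdot X_{xy}u_y=a_{xy}\cdot(u_y\times u_x)$, and each site belongs to $2d$ bonds. With \eqref{cs} we conclude that
\[
\pm\frac1{L^d}\sum_\bd a_{xy}\cdot\ev{u_y\times u_x}_\Gamma-\frac d2\,\eps^2\alpha(\Gamma,\sigma)\leq\eps^2\cE(\Gamma,\sigma)\,,
\]
which is \eqref{en2}.\qed

\subsection{Proof of Proposition~\ref{prop:pin}}

\begin{proof}[Proof of part (a)]
A translation by $\mathsf e_1$, followed by a rotation of all spins through $\pi$ about the first axis, leaves $H_\kappa$ invariant and maps $N^{(3)}_x$ to $N^{(3)}_{x+\mathsf e_1}$. The same holds for the other lattice directions. Hence $\mu(\kappa):=\langle N^{(3)}_x\rangle_\kappa$ is independent of $x$, and by \eqref{count}
\begin{equation}\label{alphakappa}
\ev{|w_x|^2}_\kappa=\alpha(\Gamma_\kappa,\sigma^0)=\frac1S+2\big(1-\mu(\kappa)\big)\,.
\end{equation}
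Invariance under rotations about $\mathbf z$ shows that $\ev{w_x\times w_y}_\kappa$ is parallel to $\mathbf z$. Its third component is the expectation of $s^{(1)}_xs^{(2)}_y-s^{(2)}_xs^{(1)}_y$. In the standard basis this Hermitian matrix is purely imaginary, while $\Gamma_\kappa$ is real. So the expectation vanishes.
\end{proof}

The other two parts need some preparation. The free energy $F_\kappa:=-T\log\Tr\E^{-H_\kappa/T}$ is concave in $\kappa$, with $F_0=F$ and $\partial_\kappa F_\kappa=L^d(1-\mu)$. As $\mu(0)=0$, the function $\mu$ is non-decreasing on $[0,\infty)$ with values in $[0,1]$. Since $w_x+w_y=s_x+s_y$ on bonds, \eqref{count} and \eqref{gibbs} give
\begin{equation}\label{pinvar}
\eps^2\cE(\Gamma,\sigma^0)+\frac\kappa2\Big(\alpha(\Gamma,\sigma^0)-\frac1S\Big)\;\geq\;\frac{F_\kappa-F}{L^d}=\int_0^\kappa\big(1-\mu(\kappa')\big)\,\D\kappa'\,,
\end{equation}
with equality for $\Gamma=\Gamma_\kappa$.

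Fix an orthonormal basis of real eigenfunctions $f$ of the lattice Laplacian, $\sum_{y\sim x}(f_x-f_y)=\omega f_x$. The eigenvalues are
\[
\omega=\sum_{j=1}^d2(1-\cos k_j)\,,\qquad k\in\tfrac{2\pi}L\Z^d\cap(-\pi,\pi]^d\,,
\]
and $\omega$ is comparable to $|k|^2$. Put $N^{(a)}(f):=\sum_xf_xN^{(a)}_x$, and let $0<\kappa\leq1$. Each commutator produces a factor $1/S$, so
\begin{equation}\label{dc}
c\big(N^{(a)}(f)\big)\lesssim\frac1{S^2}\sum_xf_x^2=\frac1{S^2}\,.
\end{equation}
In Lemma~\ref{lem:gd} take $R_{xy}=1$, and let $p_{xy}$ be $-\lambda(f_x-f_y)$ times the $a$th unit vector. Then $H_\kappa[R,p]=H_\kappa-\lambda\omega N^{(a)}(f)+\frac12\lambda^2\omega$. Its partition function is maximal at $\lambda=0$, which yields the infrared bound
\begin{equation}\label{ir}
\big\langle N^{(a)}(f)\big\rangle_\kappa=0\,,\qquad\chi\big(N^{(a)}(f)\big)\leq\frac1\omega\qquad\text{if }\omega>0\,.
\end{equation}
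This holds for every real normalised eigenfunction, not only for those in the basis.

\begin{proof}[Proof of part (b)]
We first treat the constant eigenfunction $f_0=L^{-d/2}$. The function
\[
\R^3\ni v\mapsto L^{-d}\,T\log\Tr\exp\Big(-\frac1T\Big[H_0-\sum_xv\cdot N_x\Big]\Big)
\]
is radial, with radial derivative $\mu(|v|)$. Its gradient at $v=\kappa\mathbf z$ shows that $\ev{N(f_0)}_\kappa=L^{d/2}\mu\,\mathbf z$. Its Hessian there shows that
\[
\chi\big(N^{(1)}(f_0)\big)=\chi\big(N^{(2)}(f_0)\big)=\frac{\mu}\kappa\leq\frac1\kappa\,,\qquad\chi\big(N^{(3)}(f_0)-L^{d/2}\mu\big)=\mu'\,.
\]
By Parseval's identity, $\sum_{a,f}\langle N^{(a)}(f)^2\rangle_\kappa=L^d(1+1/S)$. We subtract $L^d\mu^2$ and apply Lemma~\ref{lem:corr} with \eqref{dc} and \eqref{ir} to each variance. The result is
\begin{equation}\label{sumrule}
1-\mu\;\leq\;1+\frac1S-\mu^2\;\lesssim\;\frac1{L^d}\sum_{k\neq0}\Big(\frac T{|k|^2}+\frac1{S|k|}\Big)+\frac T{L^d}\Big(\mu'+\frac1\kappa\Big)+\frac1{SL^d}\Big(\sqrt{\mu'}+\frac1{\sqrt\kappa}\Big)\,.
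\end{equation}
The sum $L^{-d}\sum_{k\neq0}|k|^{-2}$ is $O(L)$ for $d=1$, $O(\log L)$ for $d=2$, and $O(1)$ for $d\geq3$. The sum $L^{-d}\sum_{k\neq0}|k|^{-1}$ is $O(\log L)$ for $d=1$ and $O(1)$ for $d\geq2$. So the first term on the right of \eqref{sumrule} is $O(\delta)$.

We integrate \eqref{sumrule} over $\kappa\in[\eps^4,\eps^2]$ and use $1-\mu\leq1$ on $[0,\eps^4]$. On the first interval $\int\mu'\,\D\kappa\leq1$, and hence $\int\sqrt{\mu'}\,\D\kappa\leq\eps$. We obtain
\[
\frac1{\eps^2}\int_0^{\eps^2}(1-\mu)\,\D\kappa\;\lesssim\;\eps^2+\delta+TL^{2-d}\log L+\frac{L^{1-d}}S\;\lesssim\;\delta\,.
\]
The claim follows from the case of equality in \eqref{pinvar}, because $\cE\geq0$ and $1/S\lesssim\delta$.
\end{proof}

\begin{proof}[Proof of part (c)]
We combine the argument of Mermin and Wagner \cite{MW} with its zero temperature counterpart \cite{PS,Sh}. Let $\kappa=\eps$. The integral in \eqref{pinvar} is at least $\eps(1-\mu(\eps))$, so \eqref{alphakappa} gives
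\[
\alpha(\Gamma,\sigma^0)+2\eps\,\cE(\Gamma,\sigma^0)\geq\alpha(\Gamma_\eps,\sigma^0)\,.
\]
If $\mu(\eps)\leq\frac12$, the right side is at least one. Assume therefore that $\mu(\eps)>\frac12$.

Let $f$ be a basis function with $\omega\leq2d$. Put $A:=N^{(1)}(f)$ and $Y:=N^{(2)}(\eta f)=\sum_xf_xs^{(2)}_x$. By \eqref{ccr},
\[
\big|\ev{[A,Y]}_\kappa\big|=\frac\mu S\geq\frac1{2S}\,.
\]
The function $\eta f$ is an eigenfunction with eigenvalue $4d-\omega\geq2d$, so $\chi(Y)\leq1$ by \eqref{ir}. The operator $s^{(2)}_x+s^{(2)}_y$ commutes with $s_x\cdot s_y$ and with $s_x^{(2)}$. Each bond therefore contributes $O((f_x-f_y)^2/S^2)$ to $c(Y)$, and $c(Y)\lesssim(\omega+\eps)/S^2$. Lemma~\ref{lem:corr} now gives
\[
\ev{A^2}_\kappa\gtrsim\frac T{\omega+\eps}\,,\qquad\ev{Y^2}_\kappa\lesssim T+\frac{\sqrt{\omega+\eps}}S\,.
\]
If $T\leq\sqrt{\omega+\eps}/S$, the uncertainty relation $4\ev{A^2}_\kappa\ev{Y^2}_\kappa\geq|\ev{[A,Y]}_\kappa|^2$ and the second bound imply $\ev{A^2}_\kappa\gtrsim1/(S\sqrt{\omega+\eps})$. For larger $T$ this already follows from the first bound.

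We sum over $f$ and use $|w_x|^2\geq(N^{(1)}_x)^2$. Since $\omega\leq2d$ whenever all $|k_j|\leq\pi/2$, we find
\[
\alpha(\Gamma_\eps,\sigma^0)\gtrsim\frac1{L^d}\sum_{\max_j|k_j|\leq\pi/2}\Big(\frac T{|k|^2+\eps}+\frac1{S\sqrt{|k|^2+\eps}}\Big)\,.
\]
The right side is $\gtrsim T+1/S$ in every dimension. Write $k=2\pi n/L$ with $n\in\Z^d$ and $\max_j|n_j|\leq L/4$. For $d=1$ the second term contributes $\gtrsim S^{-1}\sum_n(|n|+\sqrt L)^{-1}\gtrsim(\log L)/S$. For $d=2$ the first term contributes $\gtrsim T\sum_n(|n|^2+L)^{-1}\gtrsim T\log L$. In all cases $\alpha(\Gamma_\eps,\sigma^0)\gtrsim\delta_0$.
\end{proof}

\appendix
\section{Existence of solutions}\label{app}

Equation \eqref{schr} is a linear differential equation in finite dimensions with a smooth self-adjoint generator, so it has a unitary propagator on $[0,t_*]$.

To solve \eqref{eff}, put $D_t:=\partial_t+h\times{}$. This operator obeys the Leibniz rule for the scalar product and the cross product. The system reads $D_tm=4d\,\ell\times m$ and $D_t\ell=m\times(\Delta m-Km)$. Eliminating $\ell=\frac1{4d}\,m\times D_tm$ leads to
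\[
D_t^2m-4d\,(\Delta m-Km)=\lambda m\,,\qquad\lambda:=4d\,|\nabla m|^2+4d\,m\cdot Km-|D_tm|^2\,.
\]
This is a semilinear wave system for an $\R^3$-valued function. By the energy method (see e.g.\ \cite{SS}), smooth data on $\TT^d$ give a unique smooth solution on some time interval. The function $\rho:=|m|^2-1$ satisfies $(\partial_t^2-4d\,\Delta)\rho=2\lambda\rho$. It vanishes identically if initially $|m|=1$ and $m\cdot D_tm=0$. In that case $m$ and $\ell:=\frac1{4d}\,m\times D_tm$ solve \eqref{eff}.

Thus {\bf A2} holds, with some $t_*>0$, for all smooth initial data with $|m|=1$ and $m\cdot\ell=0$. The theorems apply on every compact interval on which the solution stays smooth. For $d=1$, $h=0$ and $K=0$ smooth solutions are global \cite{SS}, and $t_*$ is arbitrary.

\begin{thebibliography}{99}

\bibitem{AM} A.\,F.\ Andreev and V.\,I.\ Marchenko.
Symmetry and the macroscopic dynamics of magnetic materials.
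{\em Sov.\ Phys.\ Usp.}, 23:21--34, 1980.

\bibitem{BT} L.\ Bo{\ss}mann and S.\ Teufel.
Derivation of the 1d Gross--Pitaevskii equation from the 3d quantum many-body dynamics of strongly confined bosons.
{\em Ann.\ Henri Poincar\'e}, 20:1003--1049, 2019.

\bibitem{BFS} D.\ Brydges, J.\ Fr\"ohlich, and E.\ Seiler.
On the construction of quantized gauge fields.\ I.
{\em Ann.\ Phys.}, 121:227--284, 1979.

\bibitem{CHN} S.\ Chakravarty, B.\,I.\ Halperin, and D.\,R.\ Nelson.
Two-dimensional quantum Heisenberg antiferromagnet at low temperatures.
{\em Phys.\ Rev.\ B}, 39:2344--2371, 1989.

\bibitem{DLS} F.\,J.\ Dyson, E.\,H.\ Lieb, and B.\ Simon.
Phase transitions in quantum spin systems with isotropic and nonisotropic interactions.
{\em J.\ Stat.\ Phys.}, 18:335--383, 1978.

\bibitem{FPP} S.\ Farhat, D.\ P\'erice, and S.\ Petrat.
Mean-field dynamics of the Bose--Hubbard model in high dimension.
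Preprint, 2025.

\bibitem{FILS} J.\ Fr\"ohlich, R.\ Israel, E.\,H.\ Lieb, and B.\ Simon.
Phase transitions and reflection positivity.\ I.
{\em Comm.\ Math.\ Phys.}, 62:1--34, 1978.

\bibitem{FKL} J.\ Fr\"ohlich, A.\ Knowles, and E.\ Lenzmann.
Semi-classical dynamics in quantum spin systems.
{\em Lett.\ Math.\ Phys.}, 82:275--296, 2007. ArXiv:0709.4561.

\bibitem{FSS} J.\ Fr\"ohlich, B.\ Simon, and T.\ Spencer.
Infrared bounds, phase transitions and continuous symmetry breaking.
{\em Comm.\ Math.\ Phys.}, 50:79--95, 1976.

\bibitem{H1} F.\,D.\,M.\ Haldane.
Continuum dynamics of the 1-D Heisenberg antiferromagnet: identification with the $O(3)$ nonlinear sigma model.
{\em Phys.\ Lett.\ A}, 93:464--468, 1983.

\bibitem{H2} F.\,D.\,M.\ Haldane.
Nonlinear field theory of large-spin Heisenberg antiferromagnets.
{\em Phys.\ Rev.\ Lett.}, 50:1153--1156, 1983.

\bibitem{HH} B.\,I.\ Halperin and P.\,C.\ Hohenberg.
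Hydrodynamic theory of spin waves.
{\em Phys.\ Rev.}, 188:898--918, 1969.

\bibitem{KT} J.\ von Keler and S.\ Teufel.
The NLS limit for bosons in a quantum waveguide.
{\em Ann.\ Henri Poincar\'e}, 17:3321--3360, 2016.

\bibitem{KLS} T.\ Kennedy, E.\,H.\ Lieb, and B.\,S.\ Shastry.
Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets.
{\em J.\ Stat.\ Phys.}, 53:1019--1030, 1988.

\bibitem{L73} E.\,H.\ Lieb.
The classical limit of quantum spin systems.
{\em Comm.\ Math.\ Phys.}, 31:327--340, 1973.

\bibitem{L94} E.\,H.\ Lieb.
Flux phase of the half-filled band.
{\em Phys.\ Rev.\ Lett.}, 73:2158--2161, 1994.

\bibitem{MW} N.\,D.\ Mermin and H.\ Wagner.
Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models.
{\em Phys.\ Rev.\ Lett.}, 17:1133--1136, 1966.

\bibitem{Mi} H.-J.\ Mikeska.
Non-linear dynamics of classical one-dimensional antiferromagnets.
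{\em J.\ Phys.\ C}, 13:2913, 1980.

\bibitem{MPS} M.\ Moser, A.\ Prets, and W.\,L.\ Spitzer.
Time evolution of spin waves.
{\em Phys.\ Rev.\ Lett.}, 83:3542, 1999. ArXiv:cond-mat/9909146.

\bibitem{NY} B.\ Nachtergaele and H.-T.\ Yau.
Derivation of the Euler equations from quantum dynamics.
{\em Comm.\ Math.\ Phys.}, 243:485--540, 2003.

\bibitem{NP} E.\,J.\ Neves and J.\,F.\ Perez.
Long range order in the ground state of two-dimensional antiferromagnets.
{\em Phys.\ Lett.\ A}, 114:331--333, 1986.

\bibitem{OVY} S.\ Olla, S.\,R.\,S.\ Varadhan, and H.-T.\ Yau.
Hydrodynamical limit for a Hamiltonian system with weak noise.
{\em Comm.\ Math.\ Phys.}, 155:523--560, 1993.

\bibitem{P11} P.\ Pickl.
A simple derivation of mean field limits for quantum systems.
{\em Lett.\ Math.\ Phys.}, 97:151--164, 2011.

\bibitem{P15} P.\ Pickl.
Derivation of the time dependent Gross--Pitaevskii equation with external fields.
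{\em Rev.\ Math.\ Phys.}, 27:1550003, 2015.

\bibitem{PS} L.\ Pitaevskii and S.\ Stringari.
Uncertainty principle, quantum fluctuations, and broken symmetries.
{\em J.\ Low Temp.\ Phys.}, 85:377--388, 1991.

\bibitem{Sh} B.\,S.\ Shastry.
Bounds for correlation functions of the Heisenberg antiferromagnet.
{\em J.\ Phys.\ A}, 25:L249, 1992.

\bibitem{SS} J.\ Shatah and M.\ Struwe.
{\em Geometric Wave Equations}.
Courant Lecture Notes in Mathematics~2, 1998.

\bibitem{Y} H.-T.\ Yau.
Relative entropy and hydrodynamics of Ginzburg--Landau models.
{\em Lett.\ Math.\ Phys.}, 22:63--80, 1991.

\end{thebibliography}
\end{document}
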